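# A Harder–Narasimhan measure for the J-equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu proved that a pair of Kähler classes is J-semistable exactly when its minimal slope equals its topological slope. We show that the birational test classes in this theorem determine a measure on the real line, whose lower endpoint is the minimal slope. This measure is the limiting distribution of the trace along every J-flow. It computes the infimum of every convex functional of the trace, including Donaldson's energy. We deduce that the Lejmi–Székelyhidi lower bound for this energy is sharp, and that every minimizing sequence converges to the Datar–Mete–Song current.

## 1. Introduction

Let $X$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $\alpha,\beta$ be Kähler classes, and fix a Kähler form $\omega\in\beta$. Write $\mathcal K$ for the set of Kähler forms in $\alpha$, and put
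$$F(\chi)=\operatorname{tr}_\chi\omega,\qquad V=\alpha^n,\qquad \mu=\frac{n\,\alpha^{n-1}\cdot\beta}{V}.$$
For an irreducible subvariety $Z\subseteq X$ of dimension $d\geq1$, put $\mu_Z=d\,(\alpha^{d-1}\cdot\beta\cdot Z)/(\alpha^d\cdot Z)$. Let $\mu_{\max}=\sup_Z\mu_Z$, where $Z=X$ is allowed. The pair $(\alpha,\beta)$ is *semistable* if $\mu_{\max}=\mu$.

A *test class* is a big and nef class $L=\pi^*\alpha-[D]$, where $\pi:Y\to X$ is a modification from a compact Kähler manifold and $D$ is an effective $\mathbb R$-divisor. The *minimal slope* of Datar–Mete–Song [DMS] is
$$\zeta=\inf_L\frac{nL^{n-1}\cdot\pi^*\beta}{L^n}.$$
The J-flow starting at $\chi_0\in\mathcal K$ is
$$\chi_t=\chi_0+dd^c\varphi_t,\qquad \dot\varphi_t=-F(\chi_t),\qquad \varphi_0=0.$$
It exists for all time [Ch2]. Donaldson's energy is $\mathcal E(\chi)=\int_X(F(\chi)-\mu)^2\chi^n$.

### Previous results

Fu [Fu] proved that semistability is equivalent to $\zeta=\mu$, as conjectured in [DMS]. Murakami [Mu] constructed weak solutions in the semistable case, and Fang–Ma [FM] determined their singular set. For arbitrary pairs, Liu [Li] proved that there is a unique Kähler current $T_\zeta\in\alpha$ with
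$$n\,\omega\wedge\langle T_\zeta^{n-1}\rangle=\zeta\langle T_\zeta^n\rangle .$$
He also proved that the J-flow converges to $T_\zeta$, smoothly off an analytic set, and that $F(\chi_t)\to\mu$ uniformly in the semistable case.

In the unstable case, part of the volume $\chi_t^n$ concentrates on that analytic set. The results above do not describe the trace on this part, so they do not determine $\inf\mathcal E$. Lejmi–Székelyhidi [LS] bounded $\inf\mathcal E$ from below using test configurations. The infimum was studied under Calabi symmetry in [LS, DMS], and [DMS, §1.2] proposed that it is governed in general by an analogue of the Harder–Narasimhan filtration.

### New results

For $c\in\mathbb R$ define
$$q_c(L)=cL^n-nL^{n-1}\cdot\pi^*\beta,\qquad \Phi(c)=\max\Big\{0,\ \sup_L q_c(L)\Big\}.$$
The function $\Phi$ is convex. We call $\nu=\Phi''$ the *Harder–Narasimhan measure* of $(\alpha,\beta)$. If one regards $L^n$ as a rank and $nL^{n-1}\cdot\pi^*\beta$ as a degree, then $\nu$ is the distribution of slopes of the resulting Harder–Narasimhan polygon. It is defined by intersection numbers alone.

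**Theorem A.**

1. For every $c\in\mathbb R$,
$$\Phi(c)=\inf_{\chi\in\mathcal K}\int_X(c-F(\chi))_+\,\chi^n .$$
2. Along every J-flow, the measures $F(\chi_t)_*(\chi_t^n)$ converge weakly to $\nu$. For every convex $g:(0,\infty)\to\mathbb R$,
$$\inf_{\chi\in\mathcal K}\int_X g(F(\chi))\,\chi^n=\lim_{t\to\infty}\int_X g(F(\chi_t))\,\chi_t^n=\int g\,d\nu .$$
3. The measure $\nu$ has mass $V$ and barycentre $\mu$, and the convex hull of its support is $[\zeta,\mu_{\max}]$. Along every J-flow, $\min_XF(\chi_t)\uparrow\zeta$ and $\max_XF(\chi_t)\downarrow\mu_{\max}$. In particular,
$$\zeta=\sup_{\chi\in\mathcal K}\min_X F(\chi).$$

Fu's theorem is the case of a point mass: by (3), each of the conditions $\zeta=\mu$ and $\mu_{\max}=\mu$ says that $\nu=V\delta_\mu$. Part (2) is the analogue of the Atiyah–Bott formula [AB].

**Theorem B.** If $(\alpha,\beta)$ is not semistable, then
$$\inf_{\chi\in\mathcal K}\mathcal E(\chi)^{1/2}=\Big(\int(x-\mu)^2d\nu\Big)^{1/2}=\sup_{\|\mathcal X\|>0}\frac{-J(\mathcal X)}{\|\mathcal X\|}.$$
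The supremum is over smooth test configurations, whose invariants are recalled in §7.

Thus the inequality of [LS] is an equality, and no projectivity assumption is needed.

**Theorem C.**

1. Put $M=2\zeta+4$. For $0<\delta\le M/(n+1)$ and every $\chi\in\mathcal K$,
$$\frac{\delta}{M^n}\int_{\{F(\chi)>\zeta+\delta\}}\omega^n\le\int_X(\zeta-F(\chi))_+\chi^n\le\sqrt{\tfrac V2\big(\mathcal E(\chi)-\inf\mathcal E\big)} .$$
Every minimizing sequence for $\mathcal E$ converges weakly to $T_\zeta$.
2. We have $\nu(\{\zeta\})=\int_X\langle T_\zeta^n\rangle$.

So the volume lost along the flow is exactly $\nu((\zeta,\infty))$.

### Sources of the methods

Bounding $q_c(L)$ by an integral over a contact set is Fu's idea. We solve a nonlinear obstacle problem by a parabolic version of Berman's penalization [Be], using an operator from [C]. The Bergman kernel inequality (5.1) and the differential inequality (6.2) are due to Liu [Li], and we reprove both. We also show that this regularization loses no absolutely continuous mass, in the spirit of [Bo]. Liu's main theorems are used only for Theorem C.

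## 2. Preliminaries

We write $dd^c=i\partial\bar\partial$, $\theta_\varphi=\theta+dd^c\varphi$ and $\Delta=\operatorname{tr}_\omega dd^c$. Let $\lambda_1\ge\dots\ge\lambda_n>0$ be the eigenvalues of a positive form $\chi$ relative to $\omega$. Then $F=\sum\lambda_i^{-1}$, and we set $P=F-\lambda_1^{-1}$.

Both $F$ and $P$ are convex increasing functions of the matrix $\chi^{-1}$. Hence they are convex decreasing functions of $\chi$. Also, $P(\chi)\le c$ implies $\chi\ge\omega/c$.

For a closed positive current $T$, let $T_{ac}$ be its absolutely continuous part. The inequality $F(T)\le c$ means that $T_{ac}>0$ and $F(T_{ac})\le c$ almost everywhere, and similarly for $P$.

Every test class satisfies $0<L^n\le V$. So $\Phi$ is nondecreasing and $V$-Lipschitz, and it vanishes exactly on $(-\infty,\zeta]$. Taking $L=\alpha$ gives $\Phi(c)\ge(c-\mu)V$.

After further blow-ups, there is an effective $\mathbb R$-divisor $E$ such that $\pi^*\alpha-[E]$ is Kähler. The classes $(1-s)L+s(\pi^*\alpha-[E])$, for $0<s<1$, are then Kähler test classes. Thus Kähler test classes suffice to compute $\Phi$ [Fu, Lemma 2].

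**Lemma 1.**

(a) Let $u$ be $\theta$-psh, let $f$ be smooth, and suppose $u\le f$. Then $(\theta_u)_{ac}=\theta_f$ almost everywhere on $\{u=f\}$.

(b) Let $\Gamma$ be a closed convex set of Hermitian matrices, stable under unitary conjugation and under adding semipositive matrices. Suppose smooth forms $\chi_j\ge0$ converge weakly to $T$, and the $\omega^n$-volume of $\{\chi_j\notin\Gamma\}$ tends to zero. Then $T_{ac}\in\Gamma$ almost everywhere.

*Proof.* (a) Let $x$ be a density point of $\{u=f\}$ and a Lebesgue point of the measure $dd^cu$. Put $v_r(z)=r^{-2}(u-f)(x+rz)$. These functions are nonpositive, satisfy $dd^cv_r\ge-C\,dd^c|z|^2$, and tend to zero locally in measure. By compactness of psh functions, $v_r\to0$ in $L^1_{loc}$. On the other hand, $dd^cv_r$ converges to the constant form $(dd^c(u-f))_{ac}(x)$. This form must therefore vanish.

(b) The set $\Gamma$ is a countable intersection of half-spaces $\{A:\operatorname{tr}(AB)\ge b\}$ with $B\ge0$. In a local unitary frame, $\operatorname{tr}(\chi_jB)\ge b\,\mathbf 1_{\{\chi_j\in\Gamma\}}$. Pass to the limit and take absolutely continuous parts. ∎

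## 3. The flow minimizes all convex functionals

Put $\mathcal E_g(\chi)=\int_Xg(F(\chi))\chi^n$.

**Proposition 2.** There is a measure $\nu_\infty$ with compact support in $(0,\infty)$ such that $F(\chi_t)_*(\chi_t^n)\to\nu_\infty$ along every J-flow. For convex $g$, we have $\inf_{\mathcal K}\mathcal E_g=\int g\,d\nu_\infty$.

*Proof.* In an $\omega$-unitary frame diagonalizing $\chi$, set
$$\mathcal Lw=\sum\lambda_i^{-2}w_{i\bar i},\qquad \langle v,w\rangle=\operatorname{Re}\sum\lambda_i^{-2}v_iw_{\bar i}.$$
The form $H=nF\chi^{n-1}-n(n-1)\omega\wedge\chi^{n-2}$ satisfies $dd^cw\wedge H=(\mathcal Lw)\chi^n$. A variation $w$ of the potential changes $F$ by $-\mathcal Lw$. For smooth $g$ this gives
$$\delta\mathcal E_g=\int_Xdd^cw\wedge\big[n(g-Fg')\chi^{n-1}+n(n-1)g'\,\omega\wedge\chi^{n-2}\big].$$
The exterior derivative of the bracket is $-g''(F)\,dF\wedge H$. Integrating by parts,
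$$\delta\mathcal E_g=\int_Xg''(F)\langle F,w\rangle\chi^n.\tag{3.1}$$

Along the flow $\dot F=\mathcal LF$, so $\min F$ is nondecreasing and $\max F$ is nonincreasing. By (3.1) with $w=-F$, the functional $\mathcal E_g$ is nonincreasing for smooth convex $g$. By approximation the same holds for all convex $g$. On a compact interval every smooth function is a difference of convex functions. Hence $F(\chi_t)_*(\chi_t^n)$ converges.

We next show that the limit does not depend on the initial form. Join two initial potentials by a segment with parameter $s\in[0,1]$, and let $\varphi_{s,t}$ be the resulting smooth family of flows. Both $w=F$ and $w=\partial_s\varphi$ solve $\dot w=\mathcal Lw$. Since $\partial_t\chi^n=-dd^cH$, any solution of this equation satisfies
$$\frac d{dt}\int_Xw^2\chi^n=\int_X\big(2w\,dd^cw-dd^c(w^2)\big)\wedge H=-2\int_X\langle w,w\rangle\chi^n .$$
So $\int_0^\infty\!\int_X\langle w,w\rangle\chi^n\,dt$ is bounded uniformly in $s$, for both choices of $w$. Apply (3.1) in the $s$-direction and use Cauchy–Schwarz. For smooth $g$ we get
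$$\int_0^\infty|\mathcal E_g(\chi_{1,t})-\mathcal E_g(\chi_{0,t})|\,dt<\infty .$$
The two limits therefore agree. The last assertion follows by starting the flow at an arbitrary $\chi\in\mathcal K$ and using monotonicity. ∎

Define
$$\Psi(c)=\inf_{\chi\in\mathcal K}\int_X(c-F(\chi))_+\chi^n=\int(c-x)_+\,d\nu_\infty(x).$$
The next two sections prove that $\Phi=\Psi$. Both functions vanish for $c\le0$.

## 4. An obstacle problem

Until the end of Proposition 3, $(Y,\omega)$ is any compact connected Kähler manifold of dimension $n$. Fix $c,M>0$ and
$$0\le a\le a_M:=\frac1{(n+1)M^{n-1}}.$$
Define
$$G(\chi)=F(\chi)-a\frac{\omega^n}{\chi^n},\qquad Q(\chi)=c\chi^n-n\omega\wedge\chi^{n-1}+a\omega^n=(c-G(\chi))\chi^n .$$
Theorems A and B use only $a=0$.

On the set $\{\chi\ge\omega/M\}$ we have $a\omega^n/\chi^n\le1/((n+1)\lambda_1)$. Hence, on this set,
$$P\le G\le F,\qquad \tfrac12\lambda_i^{-2}\le-\partial G/\partial\lambda_i\le\lambda_i^{-2}.$$
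Moreover $G$ is convex there. Indeed, its second derivative at a matrix $A$ in the direction $A^{1/2}\Xi A^{1/2}$ is
$$2\operatorname{tr}(A^{-1}\Xi^2)-\frac a{\det A}\big((\operatorname{tr}\Xi)^2+\operatorname{tr}\Xi^2\big)\ge\lambda_1^{-1}\operatorname{tr}\Xi^2 .$$

**Proposition 3.** Let $\theta$ be a Kähler form with $M\ge c+\max F(\theta)+2$, and let $f\in C^\infty(Y)$. Let $I$ be the infimum of $\int_YQ(\chi)_+$ over Kähler forms $\chi\in[\theta]$. If $I>0$, there is a $\theta$-psh function $u\le f$ such that
$$(\theta_u)_{ac}\ge\omega/M,\qquad G((\theta_u)_{ac})\le c\quad\text{a.e.},\qquad\int_{\{u=f\}}Q(\theta_f)\ge I .$$

*Proof.* We may assume $f\le0$. Choose a smooth nondecreasing function $\kappa$ with $\kappa(0)=0$, $\kappa(t)=1$ for $t\ge t_0$, and $\kappa'|f|\le1$. Put $f_t=\kappa(t)f$. For $N\ge1$ consider
$$\dot\varphi=c-G(\theta_\varphi)-b,\qquad b=c\,e^{N(\varphi-f_t)},\qquad\varphi_0=0.\tag{4.1}$$
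Let $\mathcal L_G$ be the linearization of $-G$. We first work on the maximal interval on which the solution is smooth and $\theta_\varphi>\omega/M$.

*Step 1: estimates independent of $N$.* The function $v=\dot\varphi$ satisfies
$$(\partial_t-\mathcal L_G)v=-Nb\,(v-\dot f_t),\qquad v|_{t=0}=-G(\theta).$$
Since $-1\le\dot f_t\le0$, the maximum principle gives $-1-\max F(\theta)\le v\le0$. Thus $G+b\le M-1$. In particular $\theta_\varphi\ge\omega/(M-1)$ and $b\le M$.

Let $S=\operatorname{tr}_\omega\theta_\varphi$. Convexity of $G$ and commutation of covariant derivatives give $-\Delta G\le\mathcal L_GS+CS$. The coefficients of $\mathcal L_G$ are bounded by $M^2$, so $C$ depends only on $M$ and the curvature of $\omega$. Also $\Delta b\ge Nb\,\Delta(\varphi-f_t)$. Therefore
$$(\partial_t-\mathcal L_G)S\le CS-Nb\,(S-\operatorname{tr}_\omega\theta_{f_t}).$$
At a maximum of $e^{-(C+1)t}S$ with $t>0$, this forces $S\le\operatorname{tr}_\omega\theta_{f_t}$. Hence
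$$S\le C'e^{(C+1)t},\qquad\text{with }C,C'\text{ independent of }N.\tag{4.2}$$

For fixed $N$, equation (4.1) is now concave and uniformly parabolic on bounded time intervals. The Krylov–Safonov estimate for $v$, the complex Evans–Krylov estimate [TWWY] and Schauder theory show that the solution $\varphi^N$ exists for all time.

*Step 2: the contact set.* By Step 1, a subsequence of $\varphi^N$ converges locally uniformly on $Y\times[0,\infty)$. The limit $u_t$ is nonincreasing in $t$. Each $u_t$ is $\theta$-psh with bounded $dd^cu_t$. Since $b\le M$, we have $u_t\le f_t$. For $t\ge t_0$, the compact sets $K_t=\{u_t=f\}$ decrease with $t$.

Fix $t\ge t_0$. For $s\in[t,t+1]$ put
$$Q^N_s=Q(\theta_{\varphi^N_s})=(v+b)\,\theta_{\varphi^N_s}^n.$$
By (4.2), these measures have uniformly bounded densities. Since $v\le0\le b$,
$$I\le\int_Y(Q^N_s)_+\le\int_{K_s}Q^N_s+C_t\int_{K_s}|v|\,\omega^n+C_t\int_{Y\setminus K_s}b\,\omega^n .\tag{4.3}$$
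We integrate (4.3) over $s\in[t,t+1]$ and let $N\to\infty$.

The last term tends to zero, because $b\to0$ pointwise and boundedly off $K_s$.

For the middle term, fix $y\in Y$. The set of $s\in[t,t+1]$ with $y\in K_s$ is empty or an interval $[t,s_y]$. The integral of $|v|$ over this interval is $\varphi^N_t(y)-\varphi^N_{s_y}(y)$. This tends to zero uniformly in $y$, because $u_t(y)=u_{s_y}(y)$.

For the first term, $Q^N_s\to Q(\theta_{u_s})$ weakly by Bedford–Taylor continuity. The densities are uniformly bounded, so integrals over Borel sets also converge. By Lemma 1(a), the limit of the first term is $\int_{K_s}Q(\theta_f)$.

We obtain $I\le\int_t^{t+1}\!\int_{K_s}Q(\theta_f)\,ds$. Letting $t\to\infty$ gives
$$\int_KQ(\theta_f)\ge I,\qquad K=\bigcap_tK_t.$$
In particular $K$ is nonempty. So the decreasing limit $u=\lim u_t$ is not identically $-\infty$. It is $\theta$-psh, and $\{u=f\}=K$.

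*Step 3: the subsolution property.* Choose $N_j$ such that $|\varphi^{N_j}_s-u_s|\le1/j$ for $s\in[j,j+1]$. The forms
$$\chi_j=\int_j^{j+1}\theta_{\varphi^{N_j}_s}\,ds\ \ge\ \omega/M$$
converge weakly to $\theta_u$. By convexity and (4.1),
$$G(\chi_j)\le c+\varphi^{N_j}_j-\varphi^{N_j}_{j+1}.$$
The right side tends to $c$ in $L^1$. Apply Lemma 1(b) to the sets $\{\chi\ge\omega/M,\ G(\chi)\le c+\epsilon\}$, and let $\epsilon\to0$. ∎

We return to $X$.

**Corollary 4.** Let $L=\pi^*\alpha-[D]$ be a test class containing a Kähler form $\theta$. Suppose $c>0$, $M\ge c+\max\operatorname{tr}_\theta\pi^*\omega+3$ and $0\le a\le a_M$. Then every $\chi\in\mathcal K$ satisfies
$$q_c(L)+a\beta^n\le\int_{\{\chi\ge\omega/M\}}Q(\chi)_+ .$$
In particular, taking $a=0$, we have $\Phi\le\Psi$.

*Proof.* We may assume that the left side is positive. Write $\pi^*\chi=\theta+[D]+dd^cf$. Then $f$ is smooth off $D$ and tends to $+\infty$ along $D$. By compactness of normalized $\theta$-psh functions, there is a constant $C_0$ such that every $\theta$-psh $u\le f$ satisfies $u\le C_0$. Truncate $f$ to a smooth function $\tilde f\le f$ that equals $f$ on $\{f\le C_0+1\}$ and is at least $C_0+1$ elsewhere.

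For small $\eta>0$, apply Proposition 3 on $Y$ with obstacle $\tilde f$ and background form $\omega_\eta=\pi^*\omega+\eta\theta$. Write $Q_\eta$ for the corresponding $Q$. The hypothesis holds because
$$I\ge\int_YQ_\eta(\theta)\longrightarrow q_c(L)+a\beta^n>0 .$$
The contact set lies in $\{f\le C_0\}$, where $\theta_{\tilde f}=\pi^*\chi$. By Lemma 1(a), $\pi^*\chi\ge\pi^*\omega/M$ almost everywhere on the contact set. Hence
$$\int_YQ_\eta(\theta)\le\int_{\{\pi^*\chi\ge\pi^*\omega/M\}}Q_\eta(\pi^*\chi)_+ .$$
Let $\eta\to0$. ∎

## 5. Regularization without loss of mass

**Proposition 5.** Let $R$ be either $F$ or $P$. Suppose $T=\chi_0+dd^cu\ge0$ satisfies $R(T)\le c$. Let $\mathcal I_m$ be the ideal of germs $f$ with $|f|^2e^{-mu}\in L^1_{loc}$, and let $Z_m$ be its zero set. For all large integers $m$ there are positive currents $T_m=\chi_0+dd^cu_m$ with the following properties.

1. Locally $e^{mu_m}=\sum_j\gamma_j\sum_l|f_{jl}|^2$. The finitely many functions $\gamma_j\ge0$ are smooth and have no common zero. For each $j$, the $f_{jl}$ generate $\mathcal I_m$ and the inner sum converges locally uniformly.
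2. Off $Z_m$ we have $R(T_m)\le c_m$, where $c_m\to c$.
3. For almost every $x$, we have $T_m(x)\ge(1-o(1))T_{ac}(x)$ as $m\to\infty$.

*Proof.* *Step 1: the local inequality.* Let $B$ be a coordinate ball, with $\chi_0=dd^c\rho$ near $\bar B$. Put $\phi=\rho+u$, and let $A$ be the matrix of $T_{ac}$. Since $T\ge\omega/c$, the matrix $A^{-1}$ is bounded.

Let $(f_l)$ be an orthonormal basis of the holomorphic functions in $L^2(B,e^{-m\phi})$. These functions generate $\mathcal I_m$ on $B$. Put $\mathcal B_m=\sum|f_l|^2$, and let $A_m$ be the complex Hessian of $m^{-1}\log\mathcal B_m$.

Fix $x\in B\setminus Z_m$, and let $k$ be the reproducing kernel at $x$, normalized to have norm one. Then $\sigma_m=|k|^2e^{-m\phi}dV$ is a probability measure. Let $\ell(z)=\xi(z-x)$, where $\xi\neq 0$ is a linear form.

The reproducing property shows that $\bar\ell k$ is orthogonal to all holomorphic functions. It is therefore the minimal solution of $\bar\partial s=k\,d\bar\ell$. Hörmander's estimate gives
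$$m\|\ell k\|^2\le\int|\xi|^2_{A^{-1}}\,d\sigma_m.$$
For singular $\phi$, this follows by applying the smooth estimate to the convolutions of $\phi$ and using dominated convergence.

The extremal characterization of the Bergman metric, tested on $\ell k$, gives $|\xi|^2_{A_m(x)^{-1}}\le m\|\ell k\|^2$. Consequently
$$A_m(x)^{-1}\le\int A^{-1}d\sigma_m,\qquad\int|z-x|^2d\sigma_m\le C/m.\tag{5.1}$$
Now $R$ is convex and increasing in the inverse matrix, and $\omega(x)\le(1+C|z-x|)\,\omega(z)$. So (5.1) implies
$$R(A_m(x))\le c+Cm^{-1/2}.\tag{5.2}$$

*Step 2: convergence at Lebesgue points.* Let $x\notin\bigcup_mZ_m$ be a Lebesgue point of $A$ at which the singular part of $T$ has density zero. We claim that
$$\int A^{-1}d\sigma_m\longrightarrow A(x)^{-1}.\tag{5.3}$$
Rescale by $z=x+w/\sqrt m$. By (5.1), the rescaled measures give mass at most $C/r^2$ to $\{|w|>r\}$.

Fix $r$. The currents $dd^c_w(m\phi)$ converge in mass to the constant form $A(x)$ on $\{|w|<4r\}$. They therefore have psh potentials $p_m$ on $\{|w|<2r\}$ that converge in $L^1$ to a quadratic function. To see this, subtract $A(x)$, and then subtract $dd^c$ of the Newtonian potential of the trace of the difference. The remaining closed forms have harmonic coefficients tending smoothly to zero, so the smooth $dd^c$-lemma applies.

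On $\{|w|<2r\}$, the rescaled measure has density $|g_m|^2e^{-p_m}$ with $g_m$ holomorphic. The $p_m$ are locally uniformly bounded above. The mean value inequality then bounds $g_m$ uniformly on $\{|w|\le r\}$. By the semicontinuity theorem [DK, Theorem 0.2], $e^{-p_m}$ is bounded in $L^2(\{|w|\le r\})$ for large $m$.

The densities are thus uniformly integrable on this ball. Since $A^{-1}(x+w/\sqrt m)$ tends to $A(x)^{-1}$ boundedly and in measure, letting $m\to\infty$ and then $r\to\infty$ proves (5.3).

*Step 3: gluing, following [De].* Cover $X$ by finitely many balls $B_j$ as above. Choose $\vartheta_j\in C_c^\infty(B_j)$ with $\sum\vartheta_j^2=1$, and set
$$w_j=\log\mathcal B_{j,m}-m\rho_j,\qquad u_m=\frac1m\log\sum_j\vartheta_j^2e^{w_j}.$$
Property (1) holds by construction.

On $\operatorname{supp}\vartheta_j\cap\operatorname{supp}\vartheta_k$ we have $e^{w_j}\le Ce^{w_k}$, with $C$ independent of $m$. Indeed, on a ball of fixed radius about such a point $x$, write $\rho_k-\rho_j=2\operatorname{Re}h$ with $h$ holomorphic. Multiply the normalized kernel of $B_j$ at $x$ by $e^{mh}$ and by a cutoff function. Correct the result by Hörmander's theorem on $B_k$, with weight $m(\rho_k+u)+n\log|z-x|^2$. This produces a holomorphic function on $B_k$ of bounded norm, without changing the value at $x$. The inequality follows.

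Each $\vartheta_j^2\,dd^c\log\vartheta_j^2$ is bounded. Convexity of the logarithm of a sum of exponentials therefore gives
$$T_m\ge\sum_jt_jA_{j,m}-\frac Cm\omega,\qquad t_j=\vartheta_j^2e^{w_j-mu_m},\qquad\sum_jt_j=1 .$$
By (5.2), $A_{j,m}\ge\omega/(c+1)$ for large $m$. Hence $T_m\ge(1-C'/m)\sum_jt_jA_{j,m}$. Property (2) follows from (5.2) and convexity. Property (3) follows from (5.1) and (5.3). ∎

Let $\pi$ be a log resolution of $\mathcal I_m$. By (1), we have $\pi^*T_m=\theta_m+[D_m]$, with $D_m$ effective and $\theta_m$ smooth. By (2), $\theta_m\ge\pi^*\omega/c_m$. So $L_m=[\theta_m]$ is a test class, and its intersection numbers are integrals over $X\setminus Z_m$.

Take $R=F$ and apply Fatou's lemma to the nonnegative measures $(c_m-F(T_m))T_m^n$ on $X\setminus Z_m$. Using (3) and $L_m^n\le V$, we get
$$\liminf_mq_c(L_m)\ge\int_X(c-F(T_{ac}))\,T_{ac}^n.\tag{5.4}$$

## 6. Proof of Theorem A

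**Parts (1) and (2).** Suppose $\Psi(c)>0$. Apply Proposition 3 on $X$ with $\theta=\chi_0$, $a=0$ and $f=0$. Together with Lemma 1(a), it gives a positive current $T\in\alpha$ such that
$$F(T)\le c,\qquad\int_X(c-F(T_{ac}))\,T_{ac}^n\ge\Psi(c).\tag{6.1}$$
By (5.4), $\Phi(c)\ge\Psi(c)$. With Corollary 4 we conclude that $\Phi=\Psi$. Differentiating twice gives $\nu=\nu_\infty$. Proposition 2 now yields (1) and (2).

We record what the argument has also shown.

**(∗)** *For each $c>\zeta$ there are currents $T_m$ as in Proposition 5 with $F(T_m)\le c+o(1)$ and $q_c(L_m)\to\Phi(c)$.*

**Part (3).** The mass and barycentre of $\nu$ follow from (2). Since $\Phi$ vanishes exactly on $(-\infty,\zeta]$, we have $\min\operatorname{supp}\nu=\zeta$. In particular $\zeta>0$.

Let $Z$ be a positive-dimensional irreducible subvariety of codimension $k\ge1$. The blow-up computation in [Fu, §2.2] gives test classes $L_s$, for small $s>0$, with
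$$q_c(L_s)=(c-\mu)V+\binom nk(\mu_Z-c)(\alpha^{n-k}\cdot Z)\,s^k+O(s^{k+1}).$$
If $c<\mu_Z$, it follows that $\int(x-c)_+d\nu=\Phi(c)-(c-\mu)V>0$. Together with the barycentre, this gives $\max\operatorname{supp}\nu\ge\mu_{\max}$.

Write $F_t=F(\chi_t)$. The support of $\nu$ lies in $[\min F_t,\max F_t]$ for every $t$. So it remains to prove that $\lim\min F_t\ge\zeta$ and $\lim\max F_t\le\mu_{\max}$.

Put $y=-\dot F$. In matrix notation, let $A=\chi_t$ and $\Xi=A^{-1/2}\dot AA^{-1/2}$, so that $y=\operatorname{tr}(A^{-1}\Xi)$. Differentiating the flow and using Cauchy–Schwarz,
$$(\partial_t-\mathcal L)y=-2\operatorname{tr}(A^{-1}\Xi^2)\le-2y^2/F .$$
Hence $(\partial_t-\mathcal L)(2ty-F)\le-(2y/F)(2ty-F)$. The maximum principle gives $2ty\le F$. Equivalently,
$$\sqrt t\,F_t\ \text{ is nondecreasing in }t.\tag{6.2}$$

The comparison principle gives $\min\varphi_s\le\varphi_{t+s}-\varphi_t\le\max\varphi_s$. Since $\varphi_{t+s}-\varphi_t=-\int_t^{t+s}F_r\,dr$, it follows from (6.2) that
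$$F_{t+s}\ge\Big(1+\frac st\Big)^{-1/2}\frac{-\max\varphi_s}s,\qquad F_t\le\Big(1+\frac st\Big)^{1/2}\frac{-\min\varphi_s}s.\tag{6.3}$$

By (2), $\int(\zeta-F_t)_+\chi_t^n\to0$. Also $\chi_t\ge\omega/\max F_0$. So the $\omega^n$-average $\bar F_t$ of $F_t$ satisfies
$$\liminf_{t\to\infty}\bar F_t\ge\zeta.\tag{6.4}$$
The maximum of a $\chi_0$-psh function exceeds its average by a bounded amount. Thus $\max\varphi_s\le-\zeta s+o(s)$.

For the other bound we use G. Chen's theorem [C, Theorem 1.11 of the arXiv version]. It implies that for every $c>\mu_{\max}$ there is $\chi\in\mathcal K$ solving $F(\chi)+f\omega^n/\chi^n=c$, where $f$ is a positive constant. Then $F(\chi)<c$, and comparison gives $\min\varphi_s\ge-cs-C$.

In (6.3), let $t\to\infty$, then $s\to\infty$, and finally $c\downarrow\mu_{\max}$. ∎

## 7. Proof of Theorem B

We use smooth test configurations dominating the product, and write their invariants in Hamiltonian form; see [LS, DR].

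Such a configuration consists of two pieces of data. The first is a $\mathbb C^*$-equivariant modification $\Pi:\mathcal X\to X\times\mathbb C$, with $\mathcal X$ smooth, which is an isomorphism over $\{\tau\ne0\}$. The second is a smooth $S^1$-invariant function $U$ on $X\times\mathbb C^*$ such that, on $\mathcal X$,
$$\Pi^*\chi_0+dd^c(U\circ\Pi)=\Omega+[\mathcal D].$$
Here $\mathcal D$ is an $\mathbb R$-divisor supported on the central fibre, and $\Omega$ is smooth and relatively Kähler.

In this section put $t=-\log|\tau|^2$, $\chi_t=\chi_0+dd^cU_t$ and $h_t=-\dot U_t$. Let $\bar h_t$ be the $\chi_t^n$-average of $h_t$. The invariants are
$$J(\mathcal X)=-\lim_{t\to\infty}\int_Xh_t\,(F(\chi_t)-\mu)\,\chi_t^n,\qquad\|\mathcal X\|^2=\lim_{t\to\infty}\int_X(h_t-\bar h_t)^2\chi_t^n .$$
The Hamiltonian $h$ extends smoothly to $\mathcal X$. So both limits exist, and they are given by integrals of smooth forms over the central fibre.

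The first equality in Theorem B is Theorem A(2). Call the common value $r_0$. It is positive by Theorem A(3).

**The bound $-J(\mathcal X)\le r_0\|\mathcal X\|$.** This is the inequality of [LS]. We recall an argument that works for Kähler classes. Define functionals on potentials, vanishing at $0$, by
$$dE=\chi^n,\qquad d\mathcal J=(F-\mu)\chi^n.$$
The functional $\mathcal J$ is convex along Chen's weak geodesics, and these realize the Mabuchi distance $d$ [Ch1, Ch2]. Therefore
$$\mathcal J(\varphi')-\mathcal J(\varphi)\ge-\mathcal E(\chi_0+dd^c\varphi)^{1/2}\,d(\varphi,\varphi').$$
Take $\varphi'=U_t-E(U_t)/V$. The speed of this path tends to $\|\mathcal X\|$, and the derivative of $\mathcal J$ along it tends to $J(\mathcal X)$. Divide by $t$, let $t\to\infty$, and take the infimum over $\varphi$.

**Nearly optimal configurations.** The construction is modelled on the test curves of [RW]. Fix a small rational $\epsilon>0$. Choose rational numbers $c_k=c_0+k\epsilon$, for $0\le k\le N$, with
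$$c_0\le\zeta<c_1,\qquad\max F(\chi_0)<c_N\le\max F(\chi_0)+1 .$$
Apply (∗) at $c_1,\dots,c_{N-1}$, with one large $m$ for which all $mc_k$ are integers. We obtain potentials $v_k$, currents $S_k=\chi_0+dd^cv_k$, ideals $\mathfrak a_k$ and test classes $L_k$ such that
$$F(S_k)\le c_k+\epsilon,\qquad q_{c_k}(L_k)\ge\Phi(c_k)-\epsilon/N .$$
Put $v_N=0$, $S_N=\chi_0$ and $\mathfrak a_N=\mathcal O_X$. Define
$$U^{(k)}_t=\frac1m\log\sum_{i=k}^Ne^{m(v_i-c_it)},\qquad U=U^{(1)} .$$
These functions are smooth on $X\times\mathbb C^*$, by Proposition 5(1).

Let $\mathcal X$ be an equivariant log resolution of the ideal $\sum_k\tau^{mc_k}\mathfrak a_k$, obtained by blow-ups over the central fibre. By Proposition 5(1) again, $\chi_0+dd^cU$ extends from $X\times\mathbb C^*$ to a smooth semipositive form on $\mathcal X$. The space $\mathcal X$ also carries a function $U'$ whose form is relatively Kähler. Then $(1-s)U+sU'$ defines a test configuration for $0<s<1$, and its invariants converge to those of $U$ as $s\to0$. It therefore suffices to estimate the invariants of $U$.

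Put $p_k=e^{m(v_k-c_kt-U_t)}$. Then $\sum p_k=1$, $h_t=\sum p_kc_k$, and $\chi_t\ge\sum p_kS_k$ off the poles. By convexity and continuity, $\chi_t$ is Kähler and
$$F(\chi_t)\le h_t+\epsilon.\tag{7.1}$$
We show that (7.1) is almost an equality.

For $c\in[c_k,c_{k+1}]$ set
$$W_{t,c}=\frac1m\log\Big(e^{m(v_k-ct)}+e^{mU^{(k+1)}_t}\Big).$$
Then $W_{t,c_k}=U^{(k)}_t$ and $W_{t,c_{k+1}}\ge U^{(k+1)}_t$. Since $E$ is monotone, differentiation in $c$ gives
$$\frac{E(U^{(k)}_t)-E(U^{(k+1)}_t)}t\ge\int_{c_k}^{c_{k+1}}\!\!\int_Xe^{m(v_k-ct-W_{t,c})}(\chi_0+dd^cW_{t,c})^n\,dc .$$
For $c<c_{k+1}$, the functions $W_{t,c}+ct$ converge to $v_k$ locally smoothly off the poles of $v_k$. By Fatou's lemma, the lower limit of the right side as $t\to\infty$ is at least
$$\epsilon L_k^n=q_{c_k}(L_k)-q_{c_{k-1}}(L_k)\ge\Phi(c_k)-\Phi(c_{k-1})-\epsilon/N .$$
Sum over $1\le k<N$, and use $E(U^{(N)}_t)=-c_NVt$ and $\Phi(c_0)=0$. This gives
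$$\lim_{t\to\infty}\int_Xh_t\chi_t^n=-\lim_{t\to\infty}\frac{E(U_t)}t\le c_NV-\Phi(c_{N-1})+\epsilon\le\mu V+\epsilon(V+1).$$

Recall that $\int_XF(\chi_t)\chi_t^n=\mu V$. So for large $t$, the function $h_t+\epsilon-F(\chi_t)$ has integral at most $C\epsilon$. By (7.1) it is nonnegative, and it is bounded independently of $\epsilon$. Hence
$$\|h_t-F(\chi_t)\|_{L^2(\chi_t^n)}\le\eta:=C\sqrt\epsilon,$$
with $C$ independent of $\epsilon$.

Along a sequence $t\to\infty$, the bounded quantity $\mathcal E(\chi_t)^{1/2}$ converges to some $r\ge r_0$. We obtain
$$-J(\mathcal X)\ge r(r-\eta),\qquad r-\eta\le\|\mathcal X\|\le r+\eta .$$
For small $\epsilon$ this gives $-J(\mathcal X)/\|\mathcal X\|\ge r_0-2\eta$. Let $\epsilon\to0$. ∎

When $\alpha$ is a polarization, we may perturb $\mathcal D$ so that $[\Omega]$ is rational. Ample algebraic test configurations then suffice.

## 8. Proof of Theorem C

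We use the following results of Liu [Li, Theorems 1.1 and 1.2 and their proofs].

- **(L1)** $T_\zeta$ is the only closed positive current $T\in\alpha$ with $F(T)\le\zeta$.
- **(L2)** The J-flow converges to $T_\zeta$ weakly, and locally smoothly off a proper analytic set $Z$.
- **(L3)** Some closed positive current $B\in\alpha$ satisfies $P(B)\le\zeta-\eta$ with $\eta>0$.

**Part (1).** Fix $0<\epsilon<1$. Apply (∗) with $c$ close to $\zeta$, and perturb $\theta_m$ as in §2. This gives a test class $L$ containing a Kähler form $\theta$ with $\operatorname{tr}_\theta\pi^*\omega\le\zeta+\epsilon$. In particular $q_\zeta(L)\ge-\epsilon V$.

Apply Corollary 4 with $c=\zeta$, $M=2\zeta+4$ and $a=\delta/M^n$. At points where $\chi\ge\omega/M$ and $F>\zeta+\delta$, we have $Q(\chi)\le0$. At all points, $Q(\chi)_+\le(\zeta-F)_+\chi^n+a\omega^n$. Therefore
$$-\epsilon V+a\beta^n\le\int_X(\zeta-F)_+\chi^n+a\int_{\{F\le\zeta+\delta\}}\omega^n .$$
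Letting $\epsilon\to0$ proves the first inequality.

For the second, put $e(c)=\int_X(c-F)_+\chi^n-\Phi(c)$. This function is nonnegative and $V$-Lipschitz. It has compact support, because $F_*(\chi^n)$ and $\nu$ have the same mass and barycentre. Integrating by parts twice,
$$\mathcal E(\chi)-\inf\mathcal E=2\int_{\mathbb R}e(c)\,dc\ge2e(\zeta)^2/V .$$
Since $\Phi(\zeta)=0$, this is the second inequality.

By these inequalities and Lemma 1(b), every weak limit point $T$ of a minimizing sequence satisfies $F(T)\le\zeta$. Weak compactness and (L1) complete the proof of (1).

**Part (2).** By (L2) and Theorem A(2), we have $\nu(\{\zeta\})\ge\int_KT_\zeta^n$ for every compact $K\subset X\setminus Z$. Thus $\nu(\{\zeta\})\ge\int_X\langle T_\zeta^n\rangle$.

For the converse, call a $\chi_0$-psh function $\psi$ a *barrier* if $e^\psi$ is continuous, $\{\psi=-\infty\}$ is a proper analytic set, and off this set $\psi$ is smooth with $\sup P(\chi_0+dd^c\psi)<\zeta$. Barriers exist by (L3) and Proposition 5.

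*Claim: the potential of $T_\zeta$ is bounded below by $\psi-C_\psi$ for every barrier $\psi$.*

The proof follows [We, SW]; compare also [Li]. Normalize $\psi\le0$, and choose $\delta>0$ with $P(\chi_0+dd^c\psi)\le\zeta-3\delta$. Let $\tilde\varphi_t$ be the J-flow potential normalized to have $\omega^n$-average zero. Put $W=\tilde\varphi_t-\psi$ and $S=\operatorname{tr}_\omega\chi_t$.

Since $\chi_t\ge\omega/\max F_0$, the standard second-order computation of [We] gives $(\partial_t-\mathcal L)\log S\le C_0$ for some $C_0>0$. By (6.4), there is $t_1$ with $\bar F_t\ge\zeta-\delta$ for $t\ge t_1$.

Let $b_i$ be the diagonal entries of $\chi_0+dd^c\psi$ in a unitary frame diagonalizing $\chi_t$. We have $b_i\lambda_i^{-2}-2\lambda_i^{-1}\ge-b_i^{-1}$ and $\sum_{i\ge2}b_i^{-1}\le P(\chi_0+dd^c\psi)$. So for $t\ge t_1$,
$$(\partial_t-\mathcal L)W=\bar F_t-2F+\sum_ib_i\lambda_i^{-2}\ge2\delta-2n/S .$$

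Put $\Lambda=C_0/\delta$, and apply the maximum principle to $\log S-\Lambda W$ for $t\in[t_1,t_2]$. At the maximum, either $t=t_1$ or $S\le2n/\delta$. Let $W_*$ be the minimum of $W$ on this time interval, and put $g=e^{-\Lambda(W-W_*)}$. We conclude that $gS\le C_1$, with $C_1$ independent of $t_2$.

At a time when $W_*$ is attained, $g$ is continuous, $0\le g\le1=\max g$, and
$$\Delta g\ge-\Lambda gS\ge-\Lambda C_1.$$
This inequality extends across the poles of $\psi$, because $g$ is bounded. The mean value inequality then gives $\int_Xg\,\omega^n\ge c_1>0$, with $c_1$ independent of $t_2$.

On the other hand, $g\le\min\{1,e^{-\Lambda(\tilde\varphi_t-W_*)}\}$, and the functions $\tilde\varphi_t$ are bounded in $L^1$. Hence $W_*$ is bounded below independently of $t_2$. Letting $t\to\infty$ proves the claim.

Now fix a barrier $\psi$ and $s\in(0,1)$. Take $c>\zeta$ close to $\zeta$, and let $u_m$ be the potentials from (∗). By convexity of $P$, the function $(1-s)u_m+s\psi$ is a barrier for large $m$. The claim and the monotonicity of non-pluripolar masses [BEGZ, Theorem 1.16] give
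$$\int_X\langle T_\zeta^n\rangle\ge(1-s)^nL_m^n .$$
Since $q_\zeta(L_m)\le0$,
$$L_m^n\ge\frac{q_c(L_m)}{c-\zeta}\longrightarrow\frac{\Phi(c)}{c-\zeta}\ge\nu(\{\zeta\}).$$
Let $m\to\infty$ and then $s\to0$. ∎

## 9. Two remarks

**Surfaces.** For $n=2$ and $c>0$,
$$\Phi(c)=\big(c\operatorname{vol}(\alpha-\beta/c)-\beta^2/c\big)_+ .$$
Indeed, the integral in (6.1) equals $c\int_X(T_{ac}-\omega/c)^2-\beta^2/c$. Boucksom's definition of the volume [Bo] then gives "$\le$". Conversely, if $\alpha-\beta/c$ is big with Zariski decomposition $P_c+N_c$, the test class $\alpha-N_c=P_c+\beta/c$ gives "$\ge$".

Consider an open interval in $(\zeta,\infty)$ on which the support of $N_c$ is constant. Let $\beta'$ be the orthogonal projection of $\beta$ onto the span of the components of $N_c$. On this interval the formula gives $d\nu=-2(\beta')^2c^{-3}\,dc$. So, unlike the Harder–Narasimhan measure of a vector bundle, $\nu$ can have a continuous part.

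**Morse inequalities.** In any dimension, $F(\chi)\le c$ implies $(\chi-\omega/c)^n\ge(1-F/c)\chi^n$. Hence (6.1) gives $\operatorname{vol}(\alpha-\beta/c)\ge\Phi(c)/c$. Taking $c=1$ and $L=\alpha$ recovers the inequality $\operatorname{vol}(\alpha-\beta)\ge\alpha^n-n\alpha^{n-1}\cdot\beta$, recently proved by Tosatti [To].
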